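# The maximin share gap for n additive agents is Θ(1/log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every instance with $n$ agents and any number of additive indivisible goods has an allocation giving each agent a $1-O(1/\log n)$ fraction of her maximin share. This improves the loss $O((\log\log n/\log n)^{1/8})$ of Lin, Liu, Tao, Wu and Zhang. It matches the known $\Omega(1/\log n)$ impossibility bound, and so determines the optimal loss up to a constant factor.

## 1. Introduction

There are $n$ agents with nonnegative additive valuations $v_i$ on $m$ indivisible goods. The *maximin share* (MMS) of agent $i$ is the maximum of $\min_k v_i(B_k)$ over all partitions $(B_1,\dots,B_n)$ of the goods [4]. Let $\rho_n$ be the largest number such that every $n$-agent instance has an allocation giving each agent at least $\rho_n$ times her MMS.

### Previous results

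Kurokawa, Procaccia and Wang [15] showed that $\rho_n<1$ for $n\ge3$. Feige, Sapir and Tauber [12] proved $1-\rho_n\ge n^{-4}$, and Ezra and Garbuz [8] improved this to $\Omega(1/\log^2 n)$. The best impossibility bound is
$$1-\rho_n=\Omega(1/\log n)\quad\text{for all sufficiently large } n \quad [2].$$

On the positive side, $\rho_n\ge 7/9$ for all $n$ (Huang and Zhou [14]). Feige and Grinberg [11], and independently Lin, Liu, Tao, Wu and Zhang [16], recently proved that $\rho_n\to1$. The rate in [16] is
$$1-\rho_n=O\big((\log\log n/\log n)^{1/8}\big).$$
I do not quote a rate from [11]. For loss $\varepsilon$, its bound on the size of a single exchange of bundles is already $(1/\varepsilon)^{\Omega(1/\varepsilon)}$, which is superexponential in $1/\varepsilon$.

### New result

**Theorem 1.** There is an absolute constant $C$ such that $\rho_n\ge 1-C/\log n$ for all $n\ge2$.

Together with [2], this gives
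$$1-\rho_n=\Theta(1/\log n).$$
Equivalently, the number of agents beyond which $(1-\varepsilon)$-MMS allocations always exist is $2^{\Theta(1/\varepsilon)}$. The proof of Theorem 1 does not assume any result from the recent preprints. The constant $C$ is large, so nothing is gained for small $n$. We make no claim about chores or running time.

### Method and credit

In an ordered instance, we take one agent's MMS partition as a reference, exchange some of its bundles for bundles from other agents' partitions, and apply Hall's theorem to the graph of acceptable bundles. Hsu [13, Chapter 4] also applies Hall's theorem to one agent's MMS partition, for instances with few items.

Several tools come from the recent papers:

- Deadline requests appear in [9, 10, 16].
- Lemma 3 is the dichotomy of [16], proved with the rounding method of [10].
- Section 7 is related to the block-matchings of [11]. It uses intervals on which most agents are indifferent, as do [11, 16].

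Two new steps give the tight rate.

1. Standard rounding needs $\Theta(\varepsilon^{-1}\log\varepsilon^{-1})$ item values. We show that, unless an allocation is easy to find, dual prices force almost all bundles to need only $O(1/\varepsilon)$ values (Section 4).
2. We construct a reference partition in which every bundle is acceptable to a $2^{-O(1/\varepsilon)}$ fraction of the agents. This does not require any two agents to have the same rounded valuation (Sections 5 and 6).

## 2. Setup

Logarithms are binary, and intervals of items are intervals of integers. Let $A$ be a large absolute constant, fixed in Section 7. Put
$$D=\lfloor (\log n)/A\rfloor,\qquad \varepsilon=1/D,\qquad L=10D,\qquad Y=D^{2\lceil\log^3D\rceil+12}.$$
We may assume that $n$ is large in terms of $A$. Then $D$ is large and $2^{AD}\le n\le 2^{D^2}$. **All implied constants are independent of $A$.** The number $Y=2^{O(\log^4D)}$ exceeds any fixed power of $D$, and $Y=n^{o(1)}$.

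### Normalization

If every MMS is zero, there is nothing to prove. Otherwise, let the agents with zero MMS mimic an agent with positive MMS, as in [13]. For each agent, divide each item's value by the value of its bundle in her MMS partition. Each agent $i$ now has a partition $P_i$ into $n$ bundles of value exactly 1.

By the ordering reduction [3], we may assume that the items are $1,\dots,m$ and that $v_i(1)\ge\dots\ge v_i(m)$ for every $i$. To undo this reduction, let the owner of item $k$ pick her favourite remaining original item in round $k$. Set $v_i(g)=0$ for $g>m$.

We may also assume $m\le2n^2$, at a loss of $2/n$. Indeed, items after position $n^2$ are worth at most $1/n$. Deal them cyclically into $n^2$ packs, each worth at most $2/n$ to everyone. Each agent can replace the late items in her bundles greedily by packs, leaving each bundle short by at most $2/n$. Treat the packs as items, then normalize and order again.

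It remains to give every agent value at least $1-\varepsilon$.

### Requests

A *request* $R$ is a multiset of positions in $[m]$, called *deadlines*. Its value is additive, with multiplicity. Agent $i$ *accepts* $R$ if $v_i(R)\ge1-\varepsilon$. Sets of items are special cases of requests.

Write $R(t)$ for the number of deadlines of $R$ that are at most $t$. The *load* of a list $\mathcal L$ of requests is $\mathcal L(t)=\sum_{R\in\mathcal L}R(t)$.

If $\mathcal L(t)\le t$ for all $t$, we can *serve* the list: sort all its deadlines and give item $k$ to the $k$th deadline. Each deadline receives an item no later than itself. Hence each request receives a bundle that every agent values at least as much as the request. The same works inside an interval $(a,b]$, provided all deadlines lie there and the load at $t$ is at most $t-a$.

For $0\le\alpha\le1$, let $U(N,\alpha)$ be the request with load $\lfloor\alpha\max(0,t-N)\rfloor$. Summation by parts gives
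$$v_i(U(N,\alpha))\ge\alpha\, v_i((N,m])-v_i(N+1).\tag{1}$$

**Lemma 2.** Suppose $w_1,\dots,w_k\in(0,1]$ and $\sum_a\log(2/w_a)=O(D)$. Then at most $2^{s/2+O(D)}$ vectors $z\in\mathbb Z_{\ge0}^k$ satisfy $\sum_a w_az_a\le s$.

*Proof.* Their number is at most $2^{s/2}\prod_a(1-2^{-w_a/2})^{-1}\le2^{s/2}\prod_a(4/w_a)$. ∎

## 3. Slack or prices

**Lemma 3.** Either every agent can be given an accepted bundle, or there are prices $p(1)\ge\dots\ge p(m)\ge0$ with $p([m])=n$ and
$$\sum_i(1-\kappa_i)\le D^5.$$
Here $\kappa_i$ is the least price of a request of size at most $n^3$ that agent $i$ accepts.

*Proof.* Use a variable $x_{iR}\ge0$ for each agent $i$ and each such request $R$. Minimize $\lambda$ subject to
$$\sum_Rx_{iR}=1\quad(i\in[n]),\qquad \sum_{i,R}x_{iR}R(t)\le\lambda t\quad(t\in[m]).$$
By duality, there are $y_t\ge0$ with $\sum_t ty_t=n$ such that the prices $p(g)=\sum_{t\ge g}y_t$ satisfy $\sum_i\kappa_i=n\lambda$ at the optimum. We are done if $\lambda\ge1-D^5/n$.

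Otherwise take a basic optimum, which has at most $3n^2$ nonzero entries. We round it, keeping each agent's total at most 1 and the load at most $\lambda t$. Let $s$ be the current number of fractional entries. While $s>30\log n$, set $\omega=30(\log n)/s$ and do the following.

Reduce every fractional entry by $\omega$, stopping at zero. Let $\mathcal F$ be the set of reduced entries that stay positive, and let $K(t)=\sum_{(i,R)\in\mathcal F}R(t)\le3n^5$. The load is now at most $\lambda t-\omega K(t)$. For each integer $k\ge0$, mark the first $t$ with $K(t)\ge(1+\omega)^k$, if there is one. At most $1+\log(3n^5)/\omega\le s/4$ positions are marked.

Now vary the entries in $\mathcal F$ to maximize their sum. Require nonnegativity, agent totals at most 1, and no increase of load at marked positions. Choose an optimal vertex.

If $K(t)>0$, some marked $t'\le t$ has $K(t)-K(t')\le\omega K(t)$. Thus the load at $t$ rises by at most $\omega K(t)$ and stays at most $\lambda t$. Suppose the vertex has $s'$ fractional entries. A tight agent with a fractional entry has at least two, so $s'\le s/4+s'/2$. Hence $s'\le s/2$.

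Each round loses total weight at most $30\log n$. At the end, delete the remaining fractional entries. All but $O(\log^2n)\le D^5/2$ agents now have an accepted request. Give each other agent $U(0,2/n)$, which is worth at least 1 by (1). The extra load is at most $D^5t/n\le(1-\lambda)t$, so the whole list can be served. ∎

From now on, fix such prices. The bundles of $P_i$ have average price 1, so $\kappa_i\le1$. Call $i$ *good* if $1-\kappa_i\le D^{10}/n$. At most $n/D^5$ agents are not good.

For a good agent $i$, the *excess* of $B\in P_i$ is $p(B)-\kappa_i\ge0$. Her excesses sum to at most $D^{10}$. An item is *large* for her if it is worth at least $\varepsilon/10$, and *small* otherwise. Her large items form a prefix $[N_i]$. Each bundle of $P_i$ has at most $L$ large items.

**Lemma 4.** Let $i,j$ be good.

(a) If $\varepsilon/10\le v_i(X)\le1$ for a set $X$, then $p(X)\ge v_i(X)/4$.

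(b) The small items of $i$ have total value at most $D^{12}$ to her.

(c) $|N_i-N_j|\le80D^{12}$.

*Proof.* For (a), agent $i$ accepts $\lceil1/v_i(X)\rceil$ copies of $X$, and $\kappa_i\ge1/2$.

The small items of $B\in P_i$ split into at most $2D$ sets of value at most $\varepsilon$. Deleting one such set leaves an accepted bundle, so its price is at most the excess of $B$. Thus all her small items together cost at most $2D^{11}$.

By (a), they contain at most $80D^{12}$ disjoint sets with value in $[\varepsilon/10,\varepsilon/5)$. Greedy grouping gives (b).

Every large item costs at least $\varepsilon/40$, and at most $80D^{12}$ small items do. The number of items costing at least $\varepsilon/40$ does not depend on the agent, which gives (c). ∎

## 4. Prices force few thresholds

**Lemma 5.** For each good agent $i$, there are a set $T_i\subseteq[N_i]$ of *thresholds*, containing $N_i$, and a division of $P_i$ into *regular* bundles and at most $Y$ *exceptional* bundles, with the following properties.

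(a) $\sum_{\tau\in T_i}\log(2/v_i(\tau))=O(D)$. In particular, $|T_i|=O(D)$.

(b) Only $O(\sqrt D\log D)$ thresholds have value at most $D^{-3/4}$.

(c) Let $g^\uparrow$ be the first threshold at or after $g$. Every regular bundle $B$ has price at most 2, and $i$ accepts its *regular request*, the multiset $\{g^\uparrow:g\in B\text{ large}\}$.

*Proof.* Write $v=v_i$. Let $V(\pi)$ be the greatest value of an item of price at most $\pi$, or 0 if there is none.

**Choosing a scale.** For $y\in[\varepsilon/10,v(1)]$, let $\pi(y)$ be the least price of an item worth at least $y$. Put
$$M_s(y)=\varepsilon+y-V(\pi(y)-D^{-2s}).$$
This lies in $[\varepsilon,2]$ and is nonincreasing in $s$. Call $y$ *$s$-unstable* if $M_s(y)>2M_{s+1}(y)$. Each $y$ is unstable for at most $\log(2D)$ values of $s$.

The range of $y$ has measure $O(\log D)$ under $dy/y$. So for some $1\le s\le\lceil\log^3D\rceil$, the $s$-unstable set has measure $O(1/\log D)$. Fix this $s$ and put $\lambda=D^{-2s-2}$.

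Call a bundle regular if its excess is less than $\lambda$. There are at most $D^{10}/\lambda\le Y$ other bundles. A regular bundle costs at most 2. We use the following observation repeatedly:

> A modification of a regular bundle that lowers its price by at least $\lambda$ must lower its value by more than $\varepsilon$.

For example, the small items of a regular bundle are worth less than $\varepsilon/10$ in total. Otherwise we could delete a set with value in $[\varepsilon/10,\varepsilon/5)$ and save at least $\varepsilon/40$.

**Price bins.** A *core item* is a large item of a regular bundle. Divide prices into bins $(\beta-\lambda,\beta]$ with $\beta\in\lambda\mathbb Z$, and consider only bins containing a core item. Let $\beta_g$ denote the bin of $g$. Define
$$\mu(\beta)=V(\beta)-V(\beta-2\lambda),\qquad G(\beta)=V(\beta)-V(\beta-(L+2)\lambda),$$
and let $d(g)=V(\beta_g)-v(g)$. Prices and values are both nonincreasing in the item, so $V(\beta_g-\lambda)\le v(g)\le V(\beta_g)$.

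For every large item $g$ of a regular bundle $B$, we claim
$$\mu(\beta_g)>\varepsilon,\qquad \sum_{h\in B\text{ large}}d(h)\le G(\beta_g).\tag{2}$$

For the first inequality, replace $g$ by a best item of price at most $\beta_g-2\lambda$. This saves at least $\lambda$.

For the second, replace $g$ by a best item of price at most $\beta_g-(L+2)\lambda$. Also replace each other large $h\in B$ by a best item of price at most $\beta_h$. This saves at least $\lambda$ and changes the value by $\sum_h d(h)-G(\beta_g)$.

Requests may repeat items, so both modifications are allowed. If the replacement for $g$ does not exist, delete $g$ instead, saving at least $\varepsilon/40\ge(L+1)\lambda$. This proves (2).

Call a bin *wild* if $G>5\mu$. For a wild bin, every $y\in(V(\beta-\lambda),V(\beta)]$ with $y\ge\varepsilon/10$ has $\pi(y)$ in that bin. Consequently
$$M_s(y)\ge G-\mu>4\mu,\qquad M_{s+1}(y)\le\varepsilon+\mu\le2\mu.$$
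So every such $y$ is unstable.

**The thresholds.** For each bin and each $x\in\{1,\frac12,\frac14,\dots\}$, consider the core items of the bin with values in $(x/2,x]$, if there are any. Let $w$ be the difference between their largest and smallest values. Put $z(g)=xG/2+d(g)$, and let $z_0$ be its minimum on these items.

Split these items into parts within which $z$ varies by a factor of at most $1+\varepsilon/(4G)$. Since $G>\varepsilon$, the number of parts needed is at most
$$1+8DG\ln(1+w/z_0).\tag{3}$$
Let $T_i$ consist of $N_i$ and the last item of every part. For a core item,
$$v(g)-v(g^\uparrow)\le\frac{\varepsilon z(g)}{4G(\beta_g)}\le\frac\varepsilon4\Big(v(g)+\frac{d(g)}{G(\beta_g)}\Big).$$
By (2), these losses sum to at most $\varepsilon/2$ over a regular bundle. This proves (c).

**Counting.** Fix a value of $x$ that occurs, so $x\ge\varepsilon/10$. At most one relevant bin has $V(\beta)>2x$, because such a bin also has $V(\beta-\lambda)\le x$. For that bin $z_0\ge V(\beta)-x\ge G/2$, so (3) is $O(Dx)$.

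The other bins have $\sum\mu(\beta)\le4x$ by telescoping. By (2), there are at most $4Dx$ of them. For each, $w\le G$ and $z_0\ge xG/2$, so (3) is at most
$$1+\min\{8DG\ln(3/x),\ 16Dw/x\}.\tag{4}$$

Use the first bound in (4) for non-wild bins and the second for wild bins. At scale $x$, the number of parts is at most
$$O(Dx\log(2/x))+16D\sum_{\text{wild}}w/x.$$
The sum of $w/x$ over all wild bins and all scales is at most the measure of the unstable set. Therefore
$$\sum_{\tau\in T_i}\log\frac2{v(\tau)}\le O\Big(\sum_xDx\log^2\frac2x\Big)+O\Big(\frac D{\log D}\Big)\cdot O(\log D)=O(D).$$
This is (a).

For (b), use the first bound in (4) and $G\le2x$ for all of the at most $4Dx$ bins. This gives $O((Dx)^2\log D)$ parts at scale $x$. Sum over $x\le2D^{-3/4}$. ∎

A regular request has value at most 1 to its owner. By (b), it therefore has at most $2D^{3/4}$ distinct deadlines.

Write $\tau_i(t)$ for the last element of $T_i\cup\{0\}$ at or before $t$.

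## 5. Requests with short descriptions

**Lemma 6.** Each good agent $i$ has a list $\mathcal L_i$ of $n$ requests that she accepts, with the following properties.

(a) At least $n-Y$ members are regular requests, and only $O(D)$ of these are distinct. Each threshold occurs in these members exactly as often as in the regular requests of Lemma 5.

(b) Each other member is the union of a set $X\subseteq[N_i]$ and a request $U(N_i,\alpha)$. The set $X$ has at most $L$ items and is a union of at most $12D^{0.9}$ intervals. The rates $\alpha$ are multiples of $D^{-14}$ and sum to at most $1-\varepsilon/10$.

(c) $\mathcal L_i(t)\le\min\{t,\tau_i(t)+YL\}$ for $t\le N_i$, and $\mathcal L_i(N_i)=N_i$.

*Proof.* **Regular requests.** We use the argument of Eisenbrand and Shmonin [7]. Choose multiplicities for the regular requests that preserve their total number and their multiset union, and that have the smallest possible support. Let $s$ be the size of the support.

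Two different subsets of the support cannot have both the same cardinality and the same multiset union. Otherwise, remove their intersection and exchange one for the other until some multiplicity becomes zero. Lemmas 2 and 5(a) now give $2^s\le(s+1)2^{s/2+O(D)}$. Hence $s=O(D)$.

**Large items of exceptional bundles.** We use a random exchange process in the style of [5]. Consider the large items of value at most $D^{-3/4}$. By Lemma 5(b), they split into at most $D^{0.9}$ intervals, called *groups*, on each of which $g^\uparrow$ is constant and values differ by less than $D^{-1.6}$. For this argument, perturb the values by an arbitrarily small amount so that they strictly decrease.

Split the intersection of each bundle of $P_i$ with each group into *chunks* of size $\lceil D^{0.1}\rceil$, allowing one smaller chunk. Each bundle has at most $11D^{0.9}$ chunks. For a chunk $C$, let $X_C$ be its value minus $|C|$ times the least item value in its group.

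While two chunks of a group interleave, pool their items. Give the earliest items to one chunk and the rest to the other, preserving their sizes. Choose between the two possible outcomes at random so that each chunk's expected value is unchanged.

This is a martingale on a finite state space whose steps are nonzero, so it stops almost surely. At the end, every chunk is an interval. The regular requests are unaffected, because each bundle keeps its number of items in each group.

Fix a bundle $B$ and put $\xi=D^{1.05}$. At all times, $0\le\xi X_C\le1/2$ and
$$\xi^2\sum_{C\subseteq B}X_C^2\le D^{2.1}\cdot2D^{0.1}\cdot10D\cdot D^{-3.2}=20.$$
Each step adds opposite mean-zero amounts to two of the variables $X_C$. Therefore $\prod_{C\subseteq B}(1-\xi X_C)$ is a supermartingale. For $0\le u\le1/2$ we have $e^{-u-u^2}\le1-u\le e^{-u}$. Markov's inequality thus gives
$$\Pr[B\text{ loses more than }\varepsilon/10]\le\exp(20-D^{0.05}/10)<1/Y.$$
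Fix an outcome in which no exceptional bundle suffers this loss. In the unperturbed values, each loses at most $\varepsilon/5$. Its new set of large items is the set $X$ in (b). Counting its at most $D^{3/4}$ more valuable items as singleton intervals, $X$ consists of at most $12D^{0.9}$ intervals.

**Small items.** Let $\sigma\le D^{12}$ be their total value, and let $\sigma_B$ be their value in an exceptional bundle $B$. Obtain $\alpha$ by rounding $(1-\varepsilon/10)\sigma_B/\sigma$ down to a multiple of $D^{-14}$. If $\sigma=0$, take $\alpha=0$. By (1),
$$v_i(U(N_i,\alpha))\ge\sigma_B-\varepsilon/5-D^{-2}.$$
So the resulting request is accepted.

Finally, the load on $[N_i]$ arises from a partition of $[N_i]$ by postponing each item $g$ of a regular bundle to $g^\uparrow$. There are at most $YL$ other items. This proves (c). ∎

## 6. A reference partition with popular bundles

We use the following construction twice. Given a set $S$ of good agents and $0<\eta<1$, divide $[N]$ into *$\eta$-blocks*. Starting at $a=0$, end the block $(a,b]$ at the first $b$ for which the average of $|T_j\cap(a,b]|$ over $j\in S$ exceeds $\eta$. If there is no such $b$, end it at $N$. Then continue from $b$.

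There are $O(D/\eta)$ blocks. For each block, at most an $\eta$ fraction of $S$ has a threshold in its interior $(a,b)$.

**Proposition 7.** There are a good agent $r$, with $N=N_r$, a list $\mathcal Z$ of $n$ requests, and a set $T^*\subseteq[N]$, such that:

(a) Every request is accepted by at least $n2^{-O(D)}$ good agents.

(b) Every request consists of a *head* of at most $L$ deadlines in $[N]$ and a *tail* $U(N,\alpha)$. At most $Y$ of the rates are nonzero, and they sum to at most $1-\varepsilon/10$.

(c) $\mathcal Z(t)\le t$ for $t\le N$, and $\mathcal Z(N)=N$.

(d) $\sum_{\tau\in T^*}\log(2/v_r(\tau))=O(D)$. Moreover, if $0\le a<t\le N$ and $(a,t]\cap T^*=\emptyset$, then
$$\mathcal Z(t)\le a+(t-a)/10+Y^2.$$

The plan is to replace a small part of $r$'s list by parts of other agents' lists. This creates enough slack to move all deadlines to a small common grid, on which there are few possible requests.

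*Proof.*

### Step 1: a small sample of each list

Put $\Lambda=D^5$ and fix a good agent $j$. In this proof we also count 0 as a threshold.

Choose $Q$ among the numbers $Y^2\Lambda^{3l}$, $1\le l\le\lceil\log D\rceil$, so that only $O(D/\log D)$ gaps between consecutive thresholds lie in $[Q/\Lambda,Q\Lambda]$. This is possible because these ranges are disjoint.

For an offset $o\in\{0,\dots,Q-1\}$, define the *cell* of position $t$ to be $\lfloor(t+o)/Q\rfloor$. Choose $o$ so that $[\tau,\tau+Q/\Lambda]$ lies in a single cell for every threshold $\tau$. Each threshold rules out only $Q/\Lambda$ offsets, so this is possible.

Let $0=c_0<c_1<\dots<c_k$ be the cells containing thresholds. Call a gap $c_a-c_{a-1}$ *short* if it is less than $\Lambda$. By the choices of $Q$ and $o$, there are $O(D/\log D)$ short gaps.

Suppose a regular request $R$ occurs $x_R$ times in $\mathcal L_j$. Put $\lfloor x_R/Q\rfloor$ copies of it into a list $\mathcal H_j$. Lemma 6(a) and $YL\le Q$ give
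$$\tau_j(t)/Q-O(D^2)\le\mathcal H_j(t)\le\tau_j(t)/Q.\tag{5}$$

If thresholds $\tau<\tau'$ share a cell, fewer than $Q$ regular deadlines lie in $(\tau,\tau']$. So $\mathcal H_j$ has no deadline there. Hence $\mathcal H_j$ has the same load at all thresholds in cell $c_a$. Write this load as $c_a-E_a$. By (5), $0\le E_a\le D^3$.

The *signature* of $j$ records:

- $N_j$, $Q$, $o$, and the number of requests in $\mathcal H_j$;
- the sequence $(E_0,\dots,E_k)$;
- the indices and lengths of the short gaps, and the residues of their endpoints modulo $\Lambda$.

**There are $2^{O(D)}$ signatures.** For the first entry, use Lemma 4(c), the bound $\log Q=O(\log^4D)$, and the fact that $\mathcal H_j$ has $n/Q-O(D)$ requests. The third entry has $2^{O(D)}\Lambda^{O(D/\log D)}$ possibilities.

For the second entry, define
$$z_\tau=\frac1Q\sum_R(x_R\bmod Q)\cdot(\text{multiplicity of }\tau\text{ in }R).$$
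There are $O(D)$ distinct requests $R$, each of value at most 1. Thus $\sum_\tau v_j(\tau)z_\tau=O(D)$.

If $\tau$ is the first threshold in cell $c_a$, then $E_a-E_{a-1}=z_\tau+O(1)$. Indeed, the number of regular deadlines at $\tau$ differs by at most $YL\le Q$ from its distance to the previous threshold. Since
$$\log(1+z_\tau)\le\log(1/v_j(\tau))+2v_j(\tau)z_\tau,$$
Lemma 5(a) gives $\sum_a\log(2+|E_a-E_{a-1}|)=O(D)$. The integers have a prefix-free code in which $e$ uses $O(\log(2+|e|))$ bits. As $E_0=0$, the sequence is described by $O(D)$ bits.

### Step 2: aligning the samples

Start with a largest set of good agents sharing a signature. From now on, $N,Q,o,k$ and the $E_a$ are common to all agents considered. Write $c_a^j$ for the cells of agent $j$.

We shrink this set by *pinning* indices, in a manner similar to the passage to a spread subfamily in [1]. Initially only index 0 is pinned. Let $\ell(a)$ be the distance from $a$ to the nearest pinned index.

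Suppose that, for some unpinned $a$ and some interval $J$ of $D^4$ cells, at least a $1/(8\ell(a)^2)$ fraction of the current agents have $c_a^j\in J$. Then keep only those agents and pin $a$. Repeat while possible, and call the final set $S$.

The indices with $\ell(a)\ge2^h$ at the time they are pinned are at distance at least $2^h$ from each other and from 0. So there are at most $k/2^h$ of them. Summing over $h\ge0$ gives $\sum\log\ell(a)\le2k$ over all pinnings. We therefore retain at least a $2^{-7k}$ fraction of the agents, and
$$|S|\ge n2^{-O(D)}.$$

**Claim.** Let $r\in S$, $0\le b\le k$, $c=c_b^r$ and $J=(c-D^4,c]$. At least one of the following holds.

1. $\mathcal H_j(t)\le c-E_b$ for every $j\in S$ and every $t$ in cell $c$.
2. At least half of the agents in $S$ have no threshold in the cells of $J$.

*Proof of the claim.* First suppose that some agent of $S$ has $c_a\in J$ for a pinned index $a$. Then $|c_a^j-c|<2D^4$ for all $j\in S$. We verify alternative 1.

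Suppose $a$ is an endpoint of a short gap. The recorded residues force $c_a^j=c_a^r$. All of $r$'s gaps between indices $a$ and $b$ are short, so their lengths are recorded as well. Thus $c_b^j=c$, which gives the inequality.

Suppose $a$ is not an endpoint of a short gap. Then $b=a$. If $c_a^j\le c$, every later threshold cell of $j$ exceeds $c$, so
$$\mathcal H_j(t)\le c_a^j-E_a\le c-E_b.$$
If $c_a^j>c$, then
$$\mathcal H_j(t)\le c_{a-1}^j\le c+2D^4-\Lambda\le c-E_b.$$

Now suppose that no agent has a pinned index in $J$. The cells of a pinned index lie within an interval of $D^4$ cells, so they all lie on the same side of $J$. The indices that can occur in $J$ therefore lie between two fixed consecutive pinned indices, or all after the last one. Among these indices, each value of $\ell(a)$ occurs at most twice. By the stopping rule, the fraction of agents with a threshold in $J$ is at most
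$$2\sum_{\ell\ge1}\frac1{8\ell^2}<\frac12.$$
This proves the claim.

### Step 3: a grid and a random choice of agents

Take the $D^{-2}$-blocks of $S$. In each block $(a,b]$, start at $\gamma=a$ and repeatedly apply
$$\gamma\longmapsto\min\{b,\ \gamma+1+\lfloor(\gamma-a)/Q^2\rfloor\}.$$
Let $\Gamma$ be the set of all points obtained. It contains 1 and all right endpoints of blocks, and $\log|\Gamma|=O(\log^4D)$.

Let $\gamma(t)$ be the last grid point at or before $t$. To *round* a request, replace each deadline $t\le N$ by $\gamma(t)$. This does not lower its value to anyone.

The lists $\mathcal L_j$, $j\in S$, have at most $2^D$ distinct rounded requests in total. To see this, note that the rounding of an interval of length at most $L$ is determined by its length, its first rounded deadline, and that deadline's multiplicity. By Lemmas 5 and 6, each rounded request is therefore described by $O(D^{0.9}\log^4D)$ bits.

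Call a rounded request *popular* if at least $2^{-2D}|S|$ agents of $S$ accept it. At most a $2^{-D}$ fraction of $S$ accepts any unpopular one.

Choose $r,j_1,\dots,j_D$ independently and uniformly from $S$. With positive probability, all three of the following hold.

- **(E1)** For each cell $c_b^r$ satisfying alternative 2 of the claim, some $j_l$ has no threshold in the corresponding $J$.
- **(E2)** No block has thresholds of both $j_1$ and $j_2$ in its interior.
- **(E3)** All rounded requests of the chosen agents are popular.

Indeed, the failure probabilities are $O(D)2^{-D}$, $O(D^3)D^{-4}$ and at most $(D+1)2^{-D}$, respectively. Fix such a choice.

### Step 4: exchanging and rounding

Form a list $\mathcal M$ from $\mathcal L_r$ by deleting $D$ copies of $\mathcal H_r$ and inserting $\mathcal H_{j_1},\dots,\mathcal H_{j_D}$. The deletion is possible because $D\le Q$. The common signature ensures that $\mathcal M$ has $n$ requests and that $\mathcal M(N)=N$.

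For $t\le N$, put $\sigma(t)=t-\mathcal M(t)$. Lemma 6(c) and (5) give
$$\sigma(t)\ge\Big(1-\frac DQ\Big)(t-\tau_r(t))+\frac1Q\sum_{l=1}^D(t-\tau_{j_l}(t))-Y^2.\tag{6}$$

We first show $\sigma(t)\ge0$. If $t-\tau_r(t)>Q/\Lambda$, this follows from (6). Otherwise $t$ and $\tau_r(t)$ lie in the same cell $c=c_b^r$, and $\mathcal H_r(t)=c-E_b$. In this case we claim
$$\sum_l\mathcal H_{j_l}(t)\le D(c-E_b).$$
Under alternative 1 this is immediate. Under alternative 2, every summand is at most $c$, and by (E1) one of them is at most $c-D^4$. The inequality follows because $E_b\le D^3$. Hence $\mathcal M(t)\le\mathcal L_r(t)\le t$.

Let $\mathcal Z$ be the rounding of $\mathcal M$. Properties (a) and (b) follow from (E3) and Lemma 6.

For $t\le N$, let $t^+$ be the last position in $[N]$ with $\gamma(t^+)=\gamma(t)$, and put $u=t^+-\gamma(t)$. Then $\mathcal Z(t)=\mathcal M(t^+)$.

If $u>0$, then $t^+$ lies in the interior of a block $(a,b]$, and $t^+-a\ge uQ^2$. By (E2), one of $j_1,j_2$ has no threshold in that interior. So (6) gives $\sigma(t^+)\ge uQ-Y^2\ge100u$. Whether or not $u>0$, we obtain
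$$t-\mathcal Z(t)\ge\sigma(t^+)-u\ge0.99\,\sigma(t^+)\ge u.\tag{7}$$
This proves (c).

Finally, set $T^*=T_r\cup\gamma(T_r)$. The sum in (d) is $O(D)$ by Lemma 5(a). Suppose $(a,t]$ avoids $T^*$.

If $\tau_r(t^+)\le t$, then $\tau_r(t^+)\le a$. Now (6) and (7) give $t-\mathcal Z(t)\ge0.9(t-a)-Y^2$.

If $\tau_r(t^+)>t$, then $\gamma(t)\in T^*$, so $\gamma(t)\le a$. Now (7) gives $t-\mathcal Z(t)\ge u\ge t-a$. In both cases (d) follows. ∎

## 7. Proof of Theorem 1

We trade almost all reference requests for requests drawn evenly from the agents, and then check Hall's condition.

### The tail

Call an agent *tail-served* if she values $(N,m]$ at $\varepsilon n/10$ or more. By Lemma 4, she is not good, so there are at most $n/D^5$ such agents. Give each of them the request $U(N,20D/n)$, which is worth at least 1 to her by (1).

These rates sum to at most $20/D^4\le\varepsilon/10$. Hence these requests and all tails of $\mathcal Z$ can be served together from $(N,m]$. Do so now.

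Serve the heads of $\mathcal Z$ by the sorting rule. This partitions $[N]$ into $n$ *reference bundles*. Each item retains the deadline that it serves.

At least $n-Y$ reference bundles come from requests without tails. Each of these is accepted by a good agent, so it costs at least $1-D^{10}/n$. Since the total price is at most $n$, all but $3Y$ reference bundles cost at most 2.

### Blocks

Take the $(1/10)$-blocks of all good agents in $[N]$, and cut them further at $T^*$. From now on, "block" means one of these $k=O(D)$ intervals.

Give a block $(a,b]$ the weight $w_b=\min\{1,p(b)\}$. Then
$$\sum_b\log(2/w_b)=O(D).\tag{8}$$
For endpoints in $T^*$, this follows from Lemma 4(a) and Proposition 7(d). Each original endpoint $b$, except the last two, is followed by an original block containing more than $1/10$ thresholds on average. Each such threshold $\tau\in T_i$ has $w_b\ge v_i(\tau)/4$. So Lemma 5(a) bounds the contribution of these endpoints by $O(D)$. The last two contribute $O(\log D)$.

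The *profile* $\chi(B)$ of a set $B\subseteq[N]$ lists its number of items in each block. If $p(B)\le2$, then $\sum_bw_b\chi_b(B)\le2$. By Lemma 2, such sets have $2^{O(D)}$ possible profiles.

### Offers

Put
$$s=\lceil\sqrt n\rceil,\qquad W=\lfloor\varepsilon n/10\rfloor,\qquad\theta=n^{-1/8},\qquad\delta=\frac1{20D^2}.$$

An *offer* of a good agent $i$ is the set of large items of a regular bundle of the original partition $P_i$, provided this set lies in $[N]$ and avoids the first $s$ positions of every block. By Lemmas 4 and 5, she has at least $n-D^2s$ offers. They cover all but at most $D^4s$ items of $[N]$.

Define a second grid in $[N]$. It consists of the block endpoints, the multiples of $W$, and the points $a+2^l$, $l\ge0$, within each block $(a,b]$. It has at most $D^4$ points. Let $\gamma'(t)$ be its last point at or before $t$.

The *type* of an offer $B$ is the multiset $\{\gamma'(g^\uparrow):g\in B\}$, where $g^\uparrow$ refers to the owner's thresholds. The owner accepts the type. A type has at most $2D^{3/4}$ distinct deadlines, so there are at most $2^D$ types.

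Call a good agent *active* if every type of her offers is accepted by at least $n^{0.6}$ agents. At most $2^Dn^{0.6}$ good agents are inactive. Taking $A\ge100$, the number $n'$ of active agents satisfies $n'\ge(1-2D^{-5})n$.

For an item $g$ of an offer, lying in the block $(a,b]$, define its *working deadline*
$$\hat g=\min\{\gamma'(g^\uparrow),\ g+W,\ b\}\in(a,b].$$
These deadlines form the offer's *working request*. Everyone values it at least as much as the type. We need two facts about working requests.

**Fact A.** Let $t$ lie in the interior of a block $(a,b]$, and put $u=t-a$ and $u'=\min\{u,W\}$. Averaged over active agents, the number of working deadlines in $(a,t]$, over all of an agent's offers, is at most $u-\frac34u'$. It is zero if $u\le s/2$.

*Proof.* There is a grid point in $(t,t+u']$. So $\hat g\in(a,t]$ implies $g\in(a,t+u']$. Each agent therefore contributes at most $u+u'$, and contributes nothing if $2u\le s$.

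An agent with no threshold in $(a,b)$ has $\hat g=\min\{g+W,b\}$. She contributes at most $u-u'$. At least $7/8$ of the active agents have no threshold there, which gives the bound. ∎

**Fact B.** Suppose $i_0$ is not tail-served and $i$ is active. Then $i_0$ rejects at most $(1-\delta)n$ of the working requests of $i$.

*Proof.* Postponing distinct items by at most $W$ positions loses total value at most $W$, by telescoping. So the total value of these requests to $i_0$ is at least
$$n-\varepsilon n/10-W-D^4s\ge(1-\varepsilon/2)n.$$
There are at most $n$ requests, and each is worth at most $L$. At least $\varepsilon n/(2L)=\delta n$ of them must therefore be accepted. ∎

### Small trades

We use circuit decomposition, as in the proximity theorem of [6]. Consider any matrix $M$ whose columns are signed unit vectors or vectors $\pm(1,\chi(B))$ with $p(B)\le2$.

After multiplying each block row by $w_b$, every column has $\ell_1$-norm at most 3. Hadamard's inequality and (8) thus bound every minor of $M$ by
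$$3^{k+1}\prod_bw_b^{-1}=2^{O(D)}.$$
By Cramer's rule, every extreme ray of $\{x\ge0:Mx=0\}$ has an integer generator with at most $k+2$ nonzero entries, each of size $2^{O(D)}$.

Fix $\Delta=2^{O(D)}$, with $\Delta\ge2^D$, such that:

- these generators have $\ell_1$-norm at most $\Delta$;
- sets of price at most 2 have at most $\Delta$ profiles;
- each request of $\mathcal Z$ is accepted by at least $n/\Delta$ agents.

**Now fix $A\ge100$ so that $\Delta\le n^{1/100}$.**

Call a reference bundle *usable* if it costs at most 2 and at least $s$ such reference bundles have its profile. At most $3Y+\Delta s$ are not usable.

A *trade* for an active agent consists of a multiset of her offers and an equally large multiset of usable reference bundles. The two multisets must have the same total profile and at most $\Delta$ members each.

**Fact C.** Each active agent has a finite family of trades with weights $y_T\ge0$ such that, counting multiplicities:

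- every offer and every usable reference bundle has total weight at most 1;
- the offers together have weight at least $(1-\theta)n$.

*Proof.* Take a column $(1,\chi(B))$ for each of her offers and a column $-(1,\chi(B))$ for each usable reference bundle. The bounds above on missing bundles and items show that the sum of these columns has $\ell_1$-norm at most $\Delta^2s$. Cancel this sum using signed unit columns, with total coefficient at most $\Delta^2s$.

Write the resulting nonnegative kernel vector as a nonnegative combination of the integer generators of extreme rays. The generators that use a unit column have total coefficient at most $\Delta^2s$. Discard them. The remaining generators are trades, and their offers have total weight at least
$$n-D^2s-\Delta^3s\ge(1-\theta)n.\qquad∎$$

### Sampling the trades

For every active agent and each of her trades $T$, independently select a Poisson number of copies, with mean $(1-\theta)y_T/n'$. Each offer is then selected at most $1/n'$ times in expectation.

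Each count $X$ below is a sum of these Poisson variables with coefficients in $[0,\Delta^2]$. For $K\ge\max\{\mathbb EX,\sqrt n/2\}$, Bernstein's inequality gives
$$\Pr[|X-\mathbb EX|>\theta K]\le2\exp\!\big(-\theta^2K/(3\Delta^2)\big)\le\exp(-n^{1/5}).$$
We use only polynomially many counts. So there is an outcome satisfying all of the following.

1. For each profile, the trades use no more reference bundles than there are usable ones with that profile. Here take $K$ to be the number of usable ones.
2. At least $n-3\theta n$ offers are selected. Here take $K=n$.
3. In the notation of Fact A, whenever $u>s/2$, at most $u-\frac34u'+\theta u$ selected working deadlines lie in $(a,t]$. Here take $K=u$.
4. For each agent $i_0$ and each type, the number $X$ of selected offers of that type whose working requests $i_0$ rejects is at most $(1+\theta)\mathbb EX+\theta\sqrt n$. Here take $K=\mathbb EX+\sqrt n$.

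By property 1, we can delete distinct reference bundles with the profiles specified by the selected trades. Insert the selected working requests in their place. There are again exactly $n$ requests, of which at most $3\theta n$ come from $\mathcal Z$.

### Serving the requests

For each item of a surviving reference bundle, truncate its deadline to the end of the block containing that item. Trades preserve total profiles, so each block $(a,b]$ now contains exactly $b-a$ deadlines. We check the load at each interior position $t=a+u$.

The sorting rule gave the reference deadlines at most $t$ precisely the items $1,\dots,\mathcal Z(t)$. By Proposition 7, the number of surviving reference deadlines in $(a,t]$ is therefore at most
$$\min\{u,\ u/10+Y^2,\ 3\theta nL\}\le\min\{u,\ u'/10+Y^2\}.$$

If $u\le s/2$, there are no other deadlines in $(a,t]$. If $u>s/2$, the total is at most
$$u-\tfrac34u'+\theta u+u'/10+Y^2\le u.$$
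The last inequality uses $u\le N\le10Dn$ and $u'\ge s/2$.

So every block can serve its own deadlines. Add the previously served tails to the surviving reference requests. We obtain $n$ disjoint *final bundles*. They are also disjoint from the bundles already given to tail-served agents.

### Hall's condition

Join a final bundle to every agent who accepts it, and also to every tail-served agent. Suppose a set $\mathcal B$ of final bundles has a neighbourhood $\mathcal N$ with $|\mathcal N|<|\mathcal B|$. Choose an agent $i_0\notin\mathcal N$. She is not tail-served.

Consider a bundle of $\mathcal B$ that comes from an offer. Agent $i_0$ rejects its working request. Moreover, everyone who accepts its type lies in $\mathcal N$, including every owner of an offer of that type.

Sum property 4 over the types occurring in $\mathcal B$, and apply Fact B to the active agents in $\mathcal N$. The number of bundles of $\mathcal B$ that come from offers is at most
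$$(1+\theta)\frac{|\mathcal N|(1-\delta)n}{n'}+2^D\theta\sqrt n\le(1-\delta/2)|\mathcal N|+\sqrt n.\tag{9}$$

If all bundles of $\mathcal B$ come from offers, then $|\mathcal N|\ge n^{0.6}$ by the definition of active agents. Now (9) gives $|\mathcal B|\le|\mathcal N|$.

Otherwise, $\mathcal B$ contains a bundle serving a request of $\mathcal Z$. Then $|\mathcal N|\ge n/\Delta\ge n^{0.99}$, and
$$|\mathcal B|\le(1-\delta/2)|\mathcal N|+\sqrt n+3n^{7/8}\le|\mathcal N|.$$

Both cases contradict the choice of $\mathcal B$. By Hall's theorem, the graph has a perfect matching. Allocate the final bundles along it, and assign unused items arbitrarily.

Every agent accepts either her matched bundle or her tail bundle. Undoing the normalization, each agent receives at least
$$(1-2/n)(1-1/D)=1-O(1/\log n)$$
times her maximin share. Enlarging $C$ covers the finitely many remaining values of $n$. This proves Theorem 1. ∎
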